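\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pt}{\partial_t}
\newcommand{\om}{\omega}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title[Renormalized solutions are vanishing viscosity limits]{Renormalized Solutions of the 2D Euler Equations are Vanishing Viscosity Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a weak solution of the 2D Euler equations on the torus is a vanishing viscosity limit, with initial vorticities converging in $L^1$, if and only if it is renormalized. The same construction shows that a generic integrable vorticity is completely mixed by the Euler flow along a sequence of times.
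\end{abstract}

\maketitle

\section{Introduction}
We study the vorticity form of the incompressible Euler equations on $\T^2=\R^2/\Z^2$,
\begin{equation}\label{eq:E}
\pt\om+u\cdot\nabla\om=0,\qquad u=K\star\om,
\end{equation}
where $K$ is the periodic Biot--Savart kernel, together with their viscous approximation
\begin{equation}\label{eq:NS}
\pt\om^\nu+u^\nu\cdot\nabla\om^\nu=\nu\Delta\om^\nu,\qquad u^\nu=K\star\om^\nu,\qquad \om^\nu(0)=\om^\nu_0 .
\end{equation}
No force acts in either system. One would like to know which solutions of \eqref{eq:E} can be reached as $\nu\to0$ when the smooth data $\om_0^\nu$ converge strongly.

Necessary conditions are well understood. Answering a question of \cite{LLM}, Crippa and Spirito \cite{CS} showed that for data converging in $L^p$, $1<p<2$, the limit is renormalized in the sense of DiPerna and Lions \cite{DPL}. The case $p=1$ was settled in \cite{CNSS}, and the vorticities were later shown to converge strongly \cite{CCS,NSW}. This is a real restriction, since there are weak solutions with integrable vorticity which are not renormalized \cite{BCK,Li}.

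It has remained unclear whether viscosity selects anything beyond renormalization. For bounded vorticity the question is void by Yudovich's theorem \cite{Y}, but uniqueness is now known to fail in the plane for every finite $p$ \cite{Ch,Co,HQSZ}. The viscous approximation of particular non-unique solutions has been studied, see \cite{ACM} for the forced equations and the references in \cite{HQSZ}. We know of no result that applies to an arbitrary solution. Our main theorem is the converse of the result of \cite{CS,CNSS} for $p=1$. We write $L^1_0$ for the integrable functions on $\T^2$ with zero mean, and refer to Section \ref{sec:pre} for the definitions.

\begin{theorem}\label{teo:main}
For $\om\in C([0,T];L^1_0)$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\om$ is a renormalized weak solution of \eqref{eq:E}.
\item $\om$ is a limit in $C([0,T];L^1)$ of smooth solutions of \eqref{eq:E}.
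\item There are smooth $\om^\nu_0\to\om(0)$ in $L^1$ such that the solutions of \eqref{eq:NS} converge to $\om$ in the sense of distributions as $\nu\to0$.
\end{enumerate}
The convergence in {\rm(c)} then holds in $C([0,T];L^1)$.
\end{theorem}

In particular, the class of vanishing viscosity limits is closed under concatenation and time reversal. It also has the Kneser property.

\begin{corollary}\label{cor:kneser}
For every $\om_0\in L^1_0$ the renormalized weak solutions with datum $\om_0$ form a nonempty compact connected subset of $C([0,T];L^1)$. Hence there is either one of them or a continuum.
\end{corollary}

Our second result concerns long times. \v{S}ver\'ak conjectured that the orbit of a generic bounded vorticity is not precompact, see \cite{DE}. We prove the $L^1$ counterpart, with total loss of compactness.

\begin{theorem}\label{teo:mix}
There is a dense $G_\delta$ subset of $L^1_0$ whose elements generate a unique global renormalized weak solution, and this solution satisfies
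\[
\liminf_{T\to\infty}\frac1T\int_0^T\|u(t)\|_1\,dt=0 .
\]
Consequently $\om(t_n)\rightharpoonup0$ weakly in $L^1$ for some $t_n\to\infty$, although $\|\om(t)\|_1$ is constant.
\end{theorem}

The uniqueness part follows from a standard category argument, used for $L^2$ velocities in \cite{G}. The new part is the mixing.

A mollification of a renormalized solution solves \eqref{eq:E} up to a small force. Without a stability estimate, however, the exact solution with the same datum may go elsewhere. We therefore have to hide in the initial datum, at a small cost in $L^1$, a mechanism which exerts the missing force. The next statement does this and implies both theorems. The norm $\|\cdot\|_*$, defined in \eqref{eq:star}, is the mass of the associated Reynolds stress.

\begin{theorem}\label{teo:close}
Let $\varpi,\theta$ be smooth on $[0,T]\times\T^2$ with zero mean, let $v=K\star\varpi$, and suppose that $\pt\theta+v\cdot\nabla\theta=0$. If $\delta>0$ and for all $t$
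\[
\|\varpi-\theta\|_1\le\delta,\qquad \|\pt\varpi+\dive(v\varpi)\|_*\le\delta^2,
\]
then \eqref{eq:E} has a smooth solution $\om$ of zero mean with $\sup_{t\le T}\|\om-\varpi\|_1\le C\delta$. The constant $C$ is absolute; in particular it does not depend on $T$.
\end{theorem}

In the proof we keep $\theta$ and replace $\varpi-\theta$ by many weak point vortices. We then add one very small and very fast vortex dipole, which bounces among them and pushes them at each bounce. A weak vortex can deflect the dipole through any angle, because the two can travel together for a long time. Hence any sequence of bounces can be programmed through the initial heading of the dipole. On average the bounces produce a prescribed stress of mass $\delta^2$, while the circulation needed is only of order $\delta$.

Several ingredients have precedents. Fast dipoles carry the stress in the convex integration schemes of \cite{BCK,Li}, where they are created and removed by the iteration. Here a single dipole obeys the equations exactly. A point vortex system is controlled in \cite{DG} by one vortex whose path is imposed, and steering ideal flows by small forces goes back to Shnirelman \cite{S2}. Orbits with prescribed near collisions are classical in celestial mechanics \cite{BM}, and the representation of a stress by pair forces is that of Irving and Kirkwood \cite{IK}.

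Finally, we state what is not proved. The approximating data depend on $\nu$, as they do in \cite{CS,CNSS}, and we obtain no uniform bound on their energy or on their $L^p$ norm for $p>1$. For data converging in such an $L^p$ the limit must also conserve energy \cite{CLNS}, and the characterization remains open. Theorem \ref{teo:mix} does not imply \v{S}ver\'ak's conjecture in $L^\infty$.

\section{Preliminaries}\label{sec:pre}
We identify $\R^2$ with $\mathbb C$, so that $x^\perp=\ii x$, and set $\curl=\nabla^\perp\cdot{}$. The $L^p(\T^2)$ norm is $\|\cdot\|_p$. Let $G$ be the solution of $-\Delta G=\delta_0-1$ with zero mean. Then $K=-\nabla^\perp G$, and $G+\frac1{2\pi}\log|x|$ is smooth near $0$. Since $K\star1=0$, constants may be added to solutions of \eqref{eq:E}.

We put $\Phi(r)=r(1+\log^+(1/r))$ and recall that
\begin{equation}\label{eq:K}
\|K(\cdot+h)-K\|_1\le C\Phi(|h|),\qquad \int_A|K|\le C|A|^{1/2}.
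\end{equation}
By Osgood's lemma, $0\le y(t)\le\varepsilon+C\int_0^t\Phi(y)$ forces $y\to0$ uniformly on bounded intervals as $\varepsilon\to0$.

\subsection{Weak and renormalized solutions}
Let $S\varphi$ be the symmetric part of $\nabla\nabla^\perp\varphi$. For a distribution $g$ of zero mean we set
\begin{equation}\label{eq:star}
\|g\|_*=\sup\{\langle g,\varphi\rangle:\ \varphi\in C^\infty(\T^2),\ \|S\varphi\|_\infty\le1\}.
\end{equation}
From $\nabla^\perp\varphi=2\Delta^{-1}\dive S\varphi$ we get $\|\nabla\varphi\|_\infty\le C\|S\varphi\|_\infty$. Hence $\|\dive J\|_*\le C\|J\|_1$.

\begin{lemma}\label{lem:stress}
If $g$ is smooth on $[0,T]\times\T^2$ and $\|g(t)\|_*\le\delta^2$, then $g=-\curl\dive R$ for a smooth symmetric matrix field with $\|R(t)\|_1\le2\delta^2$.
\end{lemma}
\begin{proof}
At a fixed time the Hahn--Banach theorem gives a measure $R$ of mass at most $\delta^2$. We mollify it and correct the small smooth error with the right inverse $2S\Delta^{-2}$ of $\curl\dive$. The same correction handles nearby times, and a partition of unity in $t$ concludes.
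\end{proof}

Following \cite{D,Sc}, define
\[
\langle N(f,g),\varphi\rangle=-\frac12\iint K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)f(x)g(y)\,dxdy .
\]
For smooth $\om$ we have $N(\om,\om)=\dive(u\om)$. If $h$ is a shortest representative of $x-y$, then $h^\perp\cdot(\nabla\varphi(x)-\nabla\varphi(y))=-\int_0^1h\cdot S\varphi(y+sh)h\,ds$. Therefore
\begin{equation}\label{eq:N}
\|N(f,g)\|_*\le C\|f\|_1\|g\|_1 .
\end{equation}

\begin{definition}
A function $\om\in C([0,T];L^1_0)$ is a \emph{weak solution} of \eqref{eq:E} if $\pt\om+N(\om,\om)=0$ in the sense of distributions. A function $\theta\in C([0,T];L^1)$ is a \emph{renormalized solution} of the transport equation with field $u$ if $\pt\beta(\theta)+\dive(u\beta(\theta))=0$ for every bounded $\beta\in C^1(\R)$. A \emph{renormalized weak solution} has both properties, with $\theta=\om$ and $u=K\star\om$.
\end{definition}

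For finite energy the first notion is the usual velocity formulation. The next result is due to Bouchut and Crippa \cite{BC}, with the uniqueness theorem of \cite{CNSS}; see \cite{CCS} for the periodic setting.

\begin{theorem}\label{teo:T}
Let $u=K\star\om$ with $\om\in L^\infty(0,T;L^1)$. For each $\theta_0\in L^1$ there is a unique renormalized solution $\theta$ with field $u$, and it is transported by a measure preserving flow. If fields $u_n$ of the same type converge to $u$ in $L^1((0,T)\times\T^2)$ and $\theta_{0,n}\to\theta_0$ in $L^1$, then $\theta_n\to\theta$ in $C([0,T];L^1)$.
\end{theorem}

\subsection{Vanishing viscosity limit}
For a fixed smooth datum, \eqref{eq:E} and \eqref{eq:NS} have global smooth solutions and $\om^\nu\to\om$ uniformly on bounded time intervals. For rough data we have the following compactness result.

\begin{theorem}\label{teo:comp}
Let $\om_n$ be renormalized weak solutions of \eqref{eq:E}, or smooth solutions of \eqref{eq:NS} with $\nu_n\to0$. If $\om_n(0)$ converges in $L^1_0$, then a subsequence converges in $C([0,T];L^1)$ to a renormalized weak solution.
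\end{theorem}

For \eqref{eq:NS}, the strong convergence to a renormalized solution is proved in \cite{CCS}. For \eqref{eq:E} one argues as in \cite{BBC}: the $\om_n$ are equi-integrable and weakly equicontinuous in time, so the velocities are precompact in $L^1$ and Theorem \ref{teo:T} applies. In both cases the weak formulation passes to the limit by \eqref{eq:N}. A renormalized weak solution with bounded datum stays bounded, so it is the Yudovich solution.

\subsection{The vortex-wave system}
Consider a bounded vorticity $\rho$ and point vortices $z_j$, lifted to $\R^2$, with circulations $\gamma_j\neq0$. In the vortex-wave system $\rho$ is transported by $K\star\rho+\sum_j\gamma_jK(\cdot-z_j)$, and
\[
\dot z_j=U_j(z,\rho):=K\star\rho\,(z_j)+\sum_{k\ne j}\gamma_kK(z_j-z_k).
\]
Its energy is
\[
H(z,\rho)=\frac12\sum_{j\ne k}\gamma_j\gamma_kG(z_j-z_k)+\sum_j\gamma_j\,G\star\rho\,(z_j)+\frac12\int\rho\,G\star\rho .
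\]

\begin{theorem}\label{teo:vw}
Let the points $z_j(0)$ be distinct in $\T^2$ and outside $\supp\rho_0$.
\begin{enumerate}[\rm(1)]
\item There is a unique solution up to the first collision of two point vortices. It depends continuously on $z(0)$, conserves $H$, and keeps the $z_j$ outside $\supp\rho$.
\item Suppose there is no collision in $[0,T]$. Replace each point vortex by a uniform disc of radius $a$ and the same circulation, and let $\rho^a$ be the part of the resulting Yudovich solution which comes from $\rho_0$. Then $\rho^a\to\rho$ in $C([0,T];L^1)$ as $a\to0$.
\end{enumerate}
\end{theorem}

These results are due to Marchioro and Pulvirenti \cite{MP1,MP2}, see also \cite{LM}. They are stated there in the plane, so we recall why they hold on $\T^2$. While the vortices are separated, the distance $r$ from a vortex to a fluid particle obeys $|\dot r|\le C\Phi(r)$. Thus the singularity of $K$ can be cut off in every term containing a point vortex, and (1) follows from Yudovich's argument and a direct computation.

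For (2) one uses the localization theorem of \cite{MP2}. It says that a planar disc of radius $a$, moved by its own velocity and by a divergence-free field with Lipschitz bound independent of $a$, keeps diameter $o(1)$ on $[0,T]$. This applies to the lift of each disc, with the smooth part of $K$ and the remaining vorticity as external field, as long as the pieces stay apart. The barycentres and the flow on $\supp\rho_0$ then solve the cut-off system up to $o(1)$. Osgood's lemma gives their convergence, and with it the separation.

We shall also need to compare flows whose velocities are close only in $L^1$.

\begin{lemma}\label{lem:stab}
Let $\rho_0$ be bounded and vanish outside a compact set $A$. Let $Y,\bar Y$ be injective area preserving flows on $A$, starting from the identity, which carry $\rho_0$ to $\rho,\bar\rho$ and have velocities $K\star\rho+B+B'$ and $K\star\bar\rho+\bar B$. Assume that $\int_0^T\|B'\|_1\,dt\le\varepsilon^2\le1$ and that, for some $m(t)\ge0$ and $\eta>0$,
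\[
|B(t,Y)-\bar B(t,\bar Y)|\le C\big(|Y-\bar Y|+m\big)\quad\text{whenever }|Y-\bar Y|+m\le\eta .
\]
Then there is a set $Z$ with $|Z|\le\varepsilon$ such that $Q(t)=\sup_{A\setminus Z}|Y-\bar Y|$ satisfies
\[
\|K\star(\rho-\bar\rho)\|_\infty\le C\big(\Phi(Q)+\sqrt\varepsilon\big),\qquad Q(t)\le C\sqrt\varepsilon+C\int_0^t\Phi(Q+m),
\]
the latter as long as $Q+m\le\eta$. If $\bar\rho$ is a fixed continuous function, then $\|\rho-\bar\rho\|_2\to0$ as $Q,\varepsilon\to0$.
\end{lemma}
\begin{proof}
Let $Z$ be the set where $\int_0^T|B'(t,Y)|\,dt>\varepsilon$. Write $K\star(\rho-\bar\rho)(x)=\int_A\rho_0\,[K(x-Y)-K(x-\bar Y)]$. By \eqref{eq:K}, the set $Z$ contributes at most $C\sqrt\varepsilon$, and the rest of $\{|x-\bar Y|\le2Q\}$ at most $CQ$. Elsewhere the integrand is at most $CQ|x-\bar Y|^{-2}$. This proves the first bound. The second follows by subtracting the equations for $Y$ and $\bar Y$. Finally, $\|\rho-\bar\rho\|_2^2=2\int\rho_0\,(\bar\rho\circ\bar Y-\bar\rho\circ Y)$.
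\end{proof}

\section{Proof of Theorem \ref{teo:close}}\label{sec:close}
After doubling $\delta$ we may assume that the hypotheses hold on a longer interval $[0,T']$. In Steps 1--4 we build a forced solution of the vortex-wave system. In Steps 5--8 we replace the force by a dipole. Constants may depend on $\varpi,\theta,\delta,T'$ unless they are called absolute.

\medskip\noindent\emph{Step 1. Two densities.}\smallskip

Put $f=\varpi-\theta+\delta$, so that $\int f=\delta$, $\|f\|_1\le2\delta$ and $v=K\star\theta+K\star f$. Lemma \ref{lem:stress} and the identity $\curl F=-\dive F^\perp$ give
\[
\pt f+\dive\big(vf-(\dive R)^\perp\big)=0 .
\]
This equation involves only the traceless part $R^\circ$ of $R$. We may therefore take $\tr R=4(|R^\circ|^2+\delta^4)^{1/2}$, so that $\int\tr R\le12\delta^2$. Then $q(x,e)=\tr R+4e\cdot R^\circ e$ is nonnegative for $|e|=1$, and the average of $q\,e\otimes e$ over the unit circle is $R$.

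Let $n^\pm=\frac12\big((f^2+\delta^2)^{1/2}\pm f\big)+c_0(t)$, with $c_0>0$ chosen so that their masses are $m^+=3\delta$ and $m^-=2\delta$. Define
\[
J^-=-\nabla\Delta^{-1}\pt n^-,\qquad J^+=J^-+vf-(\dive R)^\perp,
\]
and define $F^\pm$ by $(F^\pm)^\perp=\pm(J^\pm-n^\pm v)$. All these fields are smooth, and
\begin{equation}\label{eq:species}
n^+-n^-=f,\qquad \pt n^\pm+\dive J^\pm=0,\qquad F^++F^-=-\dive R .
\end{equation}

\medskip\noindent\emph{Step 2. Random paths.}\smallskip

In Steps 2--4, $o(1)$ refers to $M\to\infty$ and is uniform in time. For each sign choose $M$ independent points with law $n^\pm(0)/m^\pm$. Give them circulation $\gamma_j=\pm m^\pm/M$ and move them with velocity $J^\pm/n^\pm$. The paths $y_j$ have bounded speed, and at each time their positions are independent with bounded densities $n^\pm/m^\pm$.

Discard every path which ever comes within $M^{-3/2}$ of another. The expected number of these is $O(M^{1/2})$. Put $r=M^{-1/100}$. We claim that, with probability tending to $1$, the remaining paths satisfy at all times
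\begin{gather}
\Big|\sum_{\pm\gamma_j>0}|\gamma_j|\varphi(y_j)-\int\varphi\,n^\pm\Big|\le r^3\|\varphi\|_{W^{1,\infty}}\quad\text{for all }\varphi,\label{eq:lln}\\
M^{-2}\sum_{0<|y_j-y_k|<2r}|y_j-y_k|^{-1}=o(1).\label{eq:near}
\end{gather}
For \eqref{eq:lln}, counting points in squares of side $M^{-1/4}$ shows that the expected error at a fixed time is $O(M^{-1/4})$. We apply Markov's inequality at $O(r^{-4})$ equally spaced times.

For \eqref{eq:near}, fix a time interval of length $r$. Let $Z_{jk}$ be the supremum on it of $\min(M^{3/2},|y_j-y_k|^{-1})\mathbf 1_{|y_j-y_k|<2r}$, defined for all the original paths. Given $y_j$, the path $y_k$ comes within $s\le2r$ of it during this interval with probability at most $Crs$. Hence $\mathbb E(Z_{jk}\,|\,y_j)\le Cr\log M$ and $\mathbb EZ_{jk}^2\le CM^{3/2}$. So $M^{-2}\sum Z_{jk}$ has mean $O(r\log M)$ and variance $O(M^{-1/2})$. Chebyshev's inequality on $O(1/r)$ intervals proves the claim.

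Splitting $K$ smoothly at distance $r$, we deduce
\begin{equation}\label{eq:mf}
\sum_j|\gamma_j|\,\Big|\sum_{k\ne j}\gamma_kK(y_j-y_k)-K\star f(y_j)\Big|=o(1).
\end{equation}

A \emph{bar} is a triple $\bb=(j,k,n)$ with $j\ne k$ and $n\in\Z^2$, identified with $(k,j,-n)$. In a configuration $z$ it is the segment from $z_k+n$ to $z_j$, of length $\ell_\bb(z)=|z_j-z_k-n|$. We call it \emph{blocked} if a lift of some vortex, other than its two endpoints, lies within distance $\kappa$ of it. For fixed $M$, almost surely the following hold for all small $\kappa$ and at all times.
\begin{enumerate}
\item[(V1)] At most three bars of length at most $1/4$ are blocked.
\item[(V2)] Two blocked bars with the same $j,k$ and with lengths in $[99,101]$ lie on lines making an angle smaller than $1/10$.
\end{enumerate}

To see this, fix a time and let constants depend on $M$. A third vortex blocks a given bar with conditional probability $O(\kappa)$. Another lift of $j$ or $k$ blocks it only if $y_j-y_k-n$ is within $O(\kappa)$ of one of finitely many rational lines, which again has probability $O(\kappa)$. A point is within $O(\kappa)$ of two uniformly transversal segments with probability $O(\kappa^2)$. Thus (V2) fails with probability $O(\kappa^2)$, whichever vortices do the blocking.

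If (V1) fails, two different triples of vortices span triangles of area $O(\kappa)$ with sides at least $M^{-3/2}$. The second triple contains a vortex which is not in the first, so this also has probability $O(\kappa^2)$. Finally, a failure at some time implies the same event, with relaxed constants, at a time in $\kappa\Z$. The total probability is therefore $O(\kappa)$. Decreasing $\kappa$ only unblocks bars, so the assertion follows. We fix paths with all these properties.

\medskip\noindent\emph{Step 3. The reference motion.}\smallskip

Let $K_\eta$ be obtained from $K$ by smoothing $\log|x|$ radially in $\{|x|<\eta\}$, with $|K_\eta|\le C/|x|$. Given a measurable $\chi:\T^2\to[0,1]$, we solve for a flow $\bar Y$ and a shift $c(t)\in\R^2$, with $c(0)=0$, the system
\begin{gather*}
\bar z_j=y_j+c,\qquad \bar\rho=(\chi\theta(0))\circ\bar Y^{-1},\qquad \sum_j\gamma_j\big(\dot{\bar z}_j-K\star\bar\rho(\bar z_j)\big)=0,\\
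\pt\bar Y=\Big(K\star\bar\rho+\sum_j\gamma_jK_\eta(\cdot-\bar z_j)\Big)\circ\bar Y .
\end{gather*}
Since $\sum\gamma_j=\delta+o(1)$, the third relation is an ordinary differential equation for $c$. By Yudovich's argument there is a unique solution. By compactness and uniqueness, $(\bar Y,c)$ depends continuously on $\chi$ for the weak* topology.

Take a continuous $\Psi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. The Schauder--Tychonoff theorem gives a solution with
\[
\chi=\Psi\big(\eta^{-1}\min_{t,j}|\bar Y(t,\cdot)-\bar z_j(t)|\big).
\]
Then $\bar\rho$ is continuous and its support stays at distance at least $2\eta$ from the $\bar z_j$. In particular $K_\eta$ may be replaced by $K$ there.

Within distance $4\eta$ of $\bar z_j$, the radial component of the relative velocity is bounded by a constant $C_M$ independent of $\eta$. A particle which comes within $3\eta$ of $\bar z_j$ therefore either starts within $4\eta$ of it or spends time at least $\eta/C_M$ there. Since $\bar Y$ preserves area, $|\{\chi\ne1\}|\le C_M'\eta$. We choose $\eta=\eta(M)$ so that this is $o(1)$.

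We now use Lemma \ref{lem:stab} to compare $\bar Y$, carrying all of $\theta(0)$, with the flow of $v$. The fields $K\star f(\cdot-c)$ and $K\star f$ play the roles of $B$ and $\bar B$, with $m=|c|$. The remainder is $o(1)$ in $L^1$, by \eqref{eq:lln} and the bound on $\{\chi\ne1\}$. Moreover
\[
\sum_j\gamma_j\big(\dot y_j-K\star\theta(y_j)\big)=\int f\,(v-K\star\theta)+o(1)=\int f\,K\star f+o(1)=o(1),
\]
so $|\dot c|\le o(1)+C|c|+C\|K\star(\bar\rho-\theta)\|_\infty$. Osgood's lemma gives
\begin{equation}\label{eq:ref}
|c|+|\dot c|+\|K\star(\bar\rho-\theta)\|_\infty+\|\bar\rho-\theta\|_1=o(1).
\end{equation}

Define forces $F_j$ by $F_j^\perp=\gamma_j(\dot{\bar z}_j-U_j(\bar z,\bar\rho))$. Put $w_j=|\gamma_j|/n^\pm(y_j)$, where the sign is that of $\gamma_j$. The equation for $c$, \eqref{eq:mf} and \eqref{eq:ref} give
\begin{equation}\label{eq:forces}
\sum_jF_j=0,\qquad \sum_j|F_j-w_jF^\pm(y_j)|=o(1).
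\end{equation}
Properties (V1) and (V2) are not affected by the shift.

\medskip\noindent\emph{Step 4. The forces as compressions of bars.}\smallskip

We claim that there are bounded measurable weights $P_\bb(s)\ge0$ such that $L(s,z)=\sum_\bb P_\bb(s)\ell_\bb(z)$ satisfies
\begin{equation}\label{eq:L}
\nabla_{z_j}L(s,\bar z(s))=F_j(s),\qquad L(s,\bar z(s))=\sigma:=C_0\delta^2,
\end{equation}
where $C_0$ is absolute. Furthermore, the bars with $P_\bb(s)>0$ are unblocked at time $s$, have length at most $101$, and join every vortex to a fixed one, which we label $1$.

Let $\varphi_\lambda$ be a smooth radial probability density supported in $\{\lambda\le|x|\le2\lambda\}$, and write $e=(x-y)/|x-y|$. Consider the nonnegative kernels
\begin{align*}
k_1(x,y)&=\frac{2\varphi_\lambda(x-y)}{|x-y|}\,q\Big(\frac{x+y}2,e\Big),\\
k_2(x,y)&=2\varphi_\lambda(x-y)\big(\sup|F^-|+F^-(x)\cdot e\big).
\end{align*}
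The first is symmetric. Since $q$ is even in $e$, Taylor expansion gives
\begin{gather*}
\int k_1e\,dy=-\dive R(x)+O(\lambda),\qquad \frac12\iint k_1|x-y|=\int\tr R,\\
\int k_2e\,dy=F^-(x),\qquad \int k_2e\,dx=F^-(y)+O(\lambda),\qquad \iint k_2|x-y|=O(\lambda).
\end{gather*}
Give the short bar between two positive vortices $j,k$ the weight $w_jw_kk_1(y_j,y_k)$. Give the short bar between a negative vortex $j$ and a positive vortex $k$ the weight $w_jw_kk_2(y_j,y_k)$. Omit the blocked ones, whose total weight is $O(M^{-2})$ by (V1). Fix $\lambda$ small and then $M$ large. By \eqref{eq:species}, \eqref{eq:lln} and \eqref{eq:forces}, the resulting function $L_0$ and the residuals $r_j=F_j-\nabla_{z_j}L_0$ satisfy at $\bar z(s)$
\[
L_0\le13\delta^2,\qquad \sum_j|r_j|\le\delta^2,\qquad \sum_jr_j=0 .
\]

For $j\ne1$ choose three unit vectors at mutual angles $2\pi/3$. If some bar from $1$ to $j$ of length in $[99,101]$ is blocked, let each of them make an angle at least $\pi/6$ with its line. Approximating $100$ times these vectors within distance $1$, we find three bars from $1$ to $j$, which are unblocked by (V2). The vector $r_j$ is a nonnegative combination of their directions, with coefficients bounded by an absolute multiple of $|r_j|$. Adding these weights for every $j\neq1$ removes all residuals, including $r_1$, and leaves $L<C_0\delta^2$ for a suitable absolute $C_0$.

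The zero vector is also a positive combination of the same three directions. Adding a multiple of these combinations for all $j\ne1$ raises $L$ to exactly $\sigma$. All choices can be made measurably in $s$, and the claim follows.

\medskip\noindent\emph{Step 5. The dipole and its itinerary.}\smallskip

Let $\Gamma=\sqrt{2\pi\sigma}$. We fix $M$ so large that $\|\bar\rho-\theta\|_1\le\delta$ and that all $|\gamma_j|/\Gamma$ are below a small absolute constant. We fix $T_1\in(T,T')$, and take $\kappa$ small compared with $\eta$, $M^{-3/2}$, $T_1-T$ and $T'-T_1$. Only one parameter $d\to0$ remains. From now on $O(\cdot)$ and $o(\cdot)$ refer to it, and may depend on everything fixed so far.

The dipole consists of two further point vortices $X_\pm$ with circulations $\pm\Gamma$. We write
\[
X=\tfrac12(X_++X_-),\quad D=X_+-X_-,\quad e=-\ii D/|D|,\quad p=\Gamma|D|,\quad V=\sigma/p .
\]
In isolation it would move with velocity $Ve$. The symbols $z$, $U_j$ and $H$ refer to the system without the dipole. Put
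\[
\bar H(s)=H(\bar z(s),\bar\rho(s)),\qquad \bar p(s)=\Gamma d\exp\big((\bar H(0)-\bar H(s))/\sigma\big).
\]

Divide $[0,T_1]$ into intervals $I$ of length comparable to $\sqrt d$, with left endpoints $s_I$. To each bar with $\int_IP_\bb>0$ assign a positive even integer
\begin{equation}\label{eq:count}
N_{I,\bb}=\bar p(s_I)^{-1}\int_IP_\bb\,ds+O(1).
\end{equation}
The multigraph with these multiplicities is connected and has even degrees, so it has an Euler circuit based at vortex $1$. Concatenating the circuits gives oriented bars $\bb_0,\bb_1,\dots$, each starting at the vortex where the previous one ends.

If $\bb_n$ belongs to $I$, we set $s_n=s_I$ and denote by $\bar e_n$ the direction of $\bb_n$ in the configuration $\bar z(s_n)$. In that configuration the other lifts of vortices are at distance at least $\kappa-o(1)$ from $\bb_n$. After the last bar we put $s_n=T_1$ and choose $\bar e_n$ arbitrarily.

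We say that flight $n$ is \emph{launched} at time $t_n$ if the solution exists up to $t_n$ and, at that time,
\begin{enumerate}
\item[(L1)] $|z-\bar z(s_n)|+|t_n-s_n|\le\kappa^4$;
\item[(L2)] $e=\exp(\ii\alpha_n)\bar e_n$ with $|\alpha_n|\le\kappa^2$;
\item[(L3)] the first vortex of $\bb_n$ has a lift $x^-$ with $(x^--X)/e=-\kappa/4+\ii y$, where $y$ is real and $|y|\le\sqrt d$.
\end{enumerate}
At $t_0=0$ we take $z=\bar z(0)$, $\rho=\bar\rho(0)$, $|D|=d$, and (L2), (L3) with $y=0$. The dipole then lies outside $\supp\rho$, and Theorem \ref{teo:vw} applies. The only free parameter is $\alpha_0\in[-\kappa^2,\kappa^2]$.

\medskip\noindent\emph{Step 6. One flight.}\smallskip

Suppose that flight $n$ is launched. Let $x$ be the lift at the other end of $\bb_n$, let $l$ be its index, and put $\beta=\gamma_l/\Gamma$. We use the variables
\[
\zeta=\zeta_1+\ii\zeta_2=\frac{2\ii(x-X)}D,\qquad d\tau=\frac{2V}{|D|}\,dt,
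\]
in which $X_\pm$ sit at $\pm\ii$. Let $r_0$ be a small absolute constant. We work under the following provisional bounds, which will be recovered with room to spare:
\begin{itemize}
\item $|\zeta\mp\ii|\ge r_0/2$ and $|D|+|z-z(t_n)|\le\sqrt d$;
\item $|x-X|\le200$, and $X$ is at distance at least $\kappa/8$ from all lifts of the $z_j$ other than $x$.
\end{itemize}
Conservation of the total energy gives
\begin{equation}\label{eq:energy}
\sigma\log(|D|/d)+H(z,\rho)=\bar H(0)+O\big((1+|\zeta|)^{-1}\big)+o(1).
\end{equation}
As $H$ is bounded, $|D|$ is comparable to $d$.

The dipole gives the $j$-th vortex the velocity $W_j=\Gamma[K(z_j-X_+)-K(z_j-X_-)]$. Here $W_j=O(d)$ for $j\ne l$, and $W_l=Ve\,h+O(d)$ with $h=4/(1+\overline\zeta^{\,2})$. By \eqref{eq:K},
\begin{equation}\label{eq:mom}
\dot z_j=U_j+W_j,\qquad \Gamma\dot D=-\gamma_lW_l+O(d|\log d|).
\end{equation}
Also $|\dot X/V-e|\le C_1|\beta|/(1+|\zeta|)+O(d)$, where $C_1$ denotes constants depending only on $r_0$. With primes for $\tau$-derivatives we obtain
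\begin{equation}\label{eq:zeta}
\begin{gathered}
\zeta'=-1+h+E,\qquad |E|\le\frac{C_1|\beta|}{1+|\zeta|}+O(d|\log d|),\\
D'/D=\tfrac{\ii}2\beta h+O(d^2|\log d|).
\end{gathered}
\end{equation}
We may assume $|E|\le1/10$. The deflection $\Theta=\sgn\beta\,(\arg D-\arg D(t_n))$ satisfies
\begin{equation}\label{eq:Theta}
\Theta'=\tfrac12|\beta|\,(1+\zeta_1'-\operatorname{Re}E)+O(d^2|\log d|).
\end{equation}

If $|\zeta|\ge4$, then $\zeta_1'\le-1/2$. The flight thus has at most three consecutive legs: $\zeta_1\ge4$, then $|\zeta_1|\le4$, then $\zeta_1\le-4$. We end the third leg at the time $t_{n+1}$ at which $|D|\zeta_1/2=-\kappa/4$; this level is crossed transversally. We \emph{abandon} the flight if the second leg lasts a $\tau$-time $100/|\beta|$, or if $\zeta$ meets the slit
\[
\Sigma=\{\ii y:\ y<1\}.
\]

Any crossing of $\Sigma$ is transversal, because there $-1+h=(3+y^2)/(1-y^2)$ is real and has modulus at least $1$. Near $\pm\ii$ we have $\zeta'=\pm2\ii/\overline{(\zeta\mp\ii)}$ up to an absolutely bounded error. A full turn in the annulus $r_0/2\le|\zeta\mp\ii|\le r_0$ therefore changes the radius by at most an absolute multiple of $r_0^2$. Every full turn meets $\Sigma$. So for small $r_0$ we keep $|\zeta\mp\ii|\ge3r_0/4$ until the flight is abandoned.

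On the first and third legs we integrate \eqref{eq:zeta} in $\zeta_1$, over a range $O(1/d)$. On each of them $\Theta$ varies by at most $C_1|\beta|$, $\zeta_2$ varies by $O(|\log d|)$, and $e$ differs from its value at the far end of the leg by $O(1/|\zeta_1|+d|\log d|)$. Hence $X$ stays within $O(d|\log d|)$ of a straight line. On the second leg $X$ moves by $O(d)$. The whole flight takes time $O(d)$, and by \eqref{eq:mom} $z$ moves by $O(d)$. By (L1)--(L3), $X$ stays within $300\kappa^2$ of the reference bar while receding from $x^-$, and afterwards within $\kappa/3$ of $x$. This recovers all the provisional bounds.

Define the outcome of the flight by
\[
g=\begin{cases}\min(\Theta(t_{n+1}),6\pi)&\text{if it is completed,}\\ 6\pi&\text{if it is abandoned.}\end{cases}
\]
Then \emph{$g$ is continuous along any continuous family of launches}. Indeed, completion is an open condition, under which $t_{n+1}$ varies continuously. A crossing of $\Sigma$ persists by transversality. Finally, if the second leg of a completed flight lasts at least $50/|\beta|$, then \eqref{eq:Theta} gives $\Theta(t_{n+1})\ge22-C_1|\beta|>6\pi$.

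If $\alpha_n=\pm\kappa^2$, the dipole misses its target. By (L1) and (L3) we have $\mp\zeta_2\ge\kappa^3/|D|$ at launch, and $\mp\zeta_2$ remains large. For $\alpha_n=\kappa^2$ the slit is met, so $g=6\pi$. For $\alpha_n=-\kappa^2$ the flight is completed with $g\le C_1|\beta|$.

Let $\Theta_n\in[2\pi,4\pi)$ be given by $\bar e_{n+1}=\exp(\ii\Theta_n\sgn\beta)\bar e_n$, and set
\begin{equation}\label{eq:alpha}
\alpha_{n+1}=\alpha_n+(g-\Theta_n)\sgn\beta .
\end{equation}
Suppose that $|\alpha_{n+1}|\le\kappa^2$. Then $\pi<g<5\pi$, so the flight is completed and (L2) holds at $t_{n+1}$. Such a deflection requires $\zeta$ to enter the disc $|\zeta|\le4$. Thus $\zeta_2=O(|\log d|)$ throughout. This gives (L3) at $t_{n+1}$, and shows that $e=(x-x^-)/|x-x^-|+o(1)$ at $t_n$.

We compute the effect of such a flight. The fluid velocity is bounded in $L^1$, so $\rho$ changes by $O(d)$ in the dual of the Lipschitz functions. Since $\rho$ is bounded, $U_j$ and $H$ change by $o(1)$. By \eqref{eq:energy}, $p=p_n(1+o(1))$ when $|\zeta|\ge d^{-1/2}$, where $p_n=p(t_n)$. With $\ell_n=\ell_{\bb_n}$ it follows that
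\begin{equation}\label{eq:dt}
t_{n+1}-t_n=p_n\ell_n/\sigma+o(d).
\end{equation}
Let $\hat z^n$ be the configuration $z(t_n)$ with the first vortex of $\bb_n$, of index $k$, displaced by $\Gamma D(t_n)/\gamma_k$. We integrate \eqref{eq:mom} and use $\Gamma D=\ii pe$, $\nabla_{z_l}\ell_n=e+o(1)$ and $\nabla_{z_k}\ell_n=-e+o(1)$. This yields, for all $j$,
\begin{equation}\label{eq:dz}
\hat z^{n+1}_j-\hat z^n_j=p_n\Big(\frac{\ell_n}\sigma U_j+\frac1{\gamma_j}\nabla^\perp_{z_j}\ell_n\Big)+o(d).
\end{equation}
The right-hand sides of \eqref{eq:dt} and \eqref{eq:dz} are evaluated at $t_n$. All errors are uniform in $n$ and $\alpha_0$.

\medskip\noindent\emph{Step 7. The solution follows the reference.}\smallskip

Suppose that flights $0,\dots,n_*-1$ have been launched and completed in succession, with $|\alpha_n|\le\kappa^2$ for $n\le n_*$. We apply Lemma \ref{lem:stab} to $\rho$ and $\bar\rho$ on $[0,t_{n_*}]$. We take $A=\supp\bar\rho(0)$ and $m=|z-\bar z|$, and let $B,\bar B$ be the fields of the vortices $z,\bar z$. The hypothesis on $B$ holds because $\bar Y(t,A)$ stays at distance $2\eta$ from $\bar z$. The field $B'$ of the dipole has $\|B'\|_1=O(d|\log d|)$ by \eqref{eq:K}. Put
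\[
\mathcal E(t)=\sup_{[0,t]}\big(Q+|z-\bar z|\big)+\max_{t_n\le t}|t_n-s_n| .
\]

We argue as long as $\mathcal E\le\eta$. The functions $\bar z$, $\bar H$ and $U_j(\bar z,\bar\rho)$ are Lipschitz in time, since the particles of $\bar\rho$ have bounded speed and avoid the vortices. By Lemma \ref{lem:stab}, the values of $z$, $U_j$ and $H$ at $t_n$ differ from their reference values at $s_n$ by at most $C\Phi(\mathcal E(t_n))+o(1)$. By \eqref{eq:energy}, the same bound holds for $p_n/\bar p(s_n)-1$. We may thus insert the reference values in \eqref{eq:dt} and \eqref{eq:dz}, with an error $Cd\,\Phi(\mathcal E(t_n))+o(d)$.

Now sum these reference values over the flights of one interval $I$. By \eqref{eq:count} and \eqref{eq:L}, the sums equal, up to $O(d)$,
\[
\int_I\frac L\sigma\,ds=|I|\qquad\text{and}\qquad \int_I\Big(U_j(\bar z,\bar\rho)+\frac{F_j^\perp}{\gamma_j}\Big)ds=\int_I\dot{\bar z}_j\,ds .
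\]
There are $O(d^{-1/2})$ intervals, an incomplete one contributes $O(\sqrt d)$, and $t_{n+1}-t_n$ is comparable to $d$. Together with the bound on $Q$ this gives
\[
\mathcal E(t)\le o(1)+C\int_0^t\Phi(\mathcal E).
\]
The jumps of $\mathcal E$ are $o(1)$. Hence Osgood's lemma yields $\mathcal E=o(1)$ on all of $[0,t_{n_*}]$, uniformly in $n_*$ and $\alpha_0$. In particular (L1) holds at $t_{n_*}$, so the next flight is launched. We fix $d$ small enough for all this, and such that $\|\rho-\bar\rho\|_1\le\delta$.

\medskip\noindent\emph{Step 8. Choice of the initial heading.}\smallskip

We construct nested compact intervals $A_n$ of values of $\alpha_0$, starting from $A_0=[-\kappa^2,\kappa^2]$. On $A_n$ we require that flights $0,\dots,n$ are launched, that $t_n$ and $\alpha_n$ are continuous, and that $\alpha_n$ takes both values $\pm\kappa^2$.

By Step 6, the function \eqref{eq:alpha} is continuous on $A_n$ and takes values on both sides of $[-\kappa^2,\kappa^2]$. So it maps some compact subinterval $A_{n+1}$ exactly onto $[-\kappa^2,\kappa^2]$. By Steps 6 and 7, $A_{n+1}$ has the required properties.

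After finitely many steps we obtain an unforced solution of the vortex-wave system up to time $T_1-o(1)>T$, with $\|\rho-\theta\|_1\le2\delta$. Its point vortices have total absolute circulation at most $5\delta+2\Gamma$, an absolute multiple of $\delta$. Theorem \ref{teo:vw}(2) gives a Yudovich solution within $C\delta$ of $\theta$ in $C([0,T];L^1)$, and subtracting its mean at most doubles this distance. Finally we mollify its datum, and use Theorem \ref{teo:comp} and Yudovich's uniqueness theorem. \qed

\section{Proof of Theorem \ref{teo:main} and Corollary \ref{cor:kneser}}

\noindent\emph{Step 1. Renormalized solutions are limits of smooth solutions.}\smallskip

Assume (a), and let the subscript $h$ denote mollification in space. Then $\om_h\to\om$ in $C([0,T];L^1)$ and
\[
\pt\om_h+N(\om_h,\om_h)=N(\om_h,\om_h)-N(\om,\om)_h .
\]
Consider the maps $f\mapsto N(f_h,f_h)-N(f,f)_h$, with values measured in $\|\cdot\|_*$. They tend to zero for smooth $f$, and by \eqref{eq:N} they are uniformly Lipschitz on bounded subsets of $L^1$. So they tend to zero uniformly on the compact set $\om([0,T])$.

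The function $\om_h$ is $C^1$ in time with values in every $C^k$. A further small smoothing in time thus gives smooth $\varpi_h\to\om$ in $C([0,T];L^1)$ with
\[
\sup_t\|\pt\varpi_h+\dive(v_h\varpi_h)\|_*\to0,\qquad v_h=K\star\varpi_h .
\]
Let $\theta_h$ be transported by $v_h$ from the datum $\varpi_h(0)$. By Theorem \ref{teo:T}, $\theta_h$ converges in $C([0,T];L^1)$ to the renormalized solution with field $K\star\om$ and datum $\om(0)$. By assumption this solution is $\om$. Hence Theorem \ref{teo:close} applies to $(\varpi_h,\theta_h)$ with $\delta\to0$, and (b) follows.

\medskip\noindent\emph{Step 2. Viscosity.}\smallskip

Let $\om_n\to\om$ be as in (b). Choose $\nu_n\downarrow0$ so that, for $\nu\le\nu_n$, the solution of \eqref{eq:NS} with datum $\om_n(0)$ stays within $1/n$ of $\om_n$. The data $\om^\nu_0=\om_n(0)$, $\nu_{n+1}<\nu\le\nu_n$, give (c). Theorem \ref{teo:comp} shows that (c) implies (a) and the strong convergence.

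\medskip\noindent\emph{Step 3. Connectedness.}\smallskip

By Theorem \ref{teo:comp}, the set $\mathcal S$ of solutions with datum $\om_0$ is nonempty and compact. Suppose it splits into two nonempty compact sets at distance $3\varepsilon>0$. By the same theorem there is $r>0$ such that every smooth solution with $\|\om(0)-\om_0\|_1<r$ lies within $\varepsilon$ of $\mathcal S$. These smooth solutions form a connected set, as one sees by joining their data by segments. By Theorem \ref{teo:main} they accumulate at both parts of $\mathcal S$, which is a contradiction. \qed

\section{Proof of Theorem \ref{teo:mix}}

\noindent\emph{Step 1. Arbitrarily weak stirring removes all the energy.}\smallskip

Fix a smooth $\om_0\in L^1_0$ and $\varepsilon_0>0$. A \emph{stirring} is a smooth divergence-free field $w$ of zero mean on some time interval $[0,\tau]$, vanishing near its ends, with $\|w\|_{C^2_{t,x}}\le\varepsilon_0$. It acts on bounded data through
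\begin{equation}\label{eq:stir}
\pt\theta+(u+w)\cdot\nabla\theta=0,\qquad u=K\star\theta .
\end{equation}
Stirrings can be concatenated, and each acts weak* continuously on bounded subsets of $L^\infty$, by compactness and Yudovich's argument. We claim that the energy $\mathsf E=\frac12\|u\|_2^2$ has infimum zero on the set of states reachable from $\om_0$. The argument is in the spirit of \cite{S1}.

The weak* closure of this set is compact and invariant under stirrings. Let $\theta_*$ minimize $\mathsf E$ on it, and put $u_*=K\star\theta_*$ and $\psi=G\star\theta_*$. No stirring lowers the energy of $\theta_*$.

Take a smooth divergence-free $W$ of zero mean and $\chi\in C^\infty_c(0,1)$ with $\int\chi=1$. Set $\tau=|\varepsilon|^{1/4}$ and $a(t)=\varepsilon\tau^{-1}\chi(t/\tau)$. For small $\varepsilon$ the field $w=aW$ is a stirring, and we apply it to $\theta_*$. With $\mathbb P$ the projection on divergence-free fields of zero mean,
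\begin{equation}\label{eq:vel}
\begin{gathered}
\pt u+\mathbb P\big(u\cdot\nabla u+a\theta W^\perp\big)=0,\\
\mathsf E(\tau)-\mathsf E(0)=-\int_0^\tau a\int\nabla W:u\otimes u\,dxdt .
\end{gathered}
\end{equation}
The last expression equals $-\varepsilon\int\nabla W:u_*\otimes u_*+o(\varepsilon)$. Since $\varepsilon$ may have either sign, $u_*$ is a steady Euler flow.

Yudovich's energy estimate for $y=\|u-u_*\|_2$ now reads $\dot y\le C\Phi(y)+C|a|$. As $\tau\log|\varepsilon|\to0$, it gives $y\le C|\varepsilon|$. By \eqref{eq:vel}, uniformly for $s\in[0,1]$,
\[
\varepsilon^{-1}\big(u(s\tau)-u_*\big)\rightharpoonup u_1\int_0^s\chi\quad\text{in }L^2,\qquad u_1=-\mathbb P(\theta_*W^\perp).
\]
We insert this in the energy identity. Using $-\int\nabla W:u\otimes u=\int(\curl u)\,W\cdot u^\perp$, $\curl u_1=-\dive(\theta_*W)$ and $u_*^\perp=\nabla\psi$, we find
\[
0\le\lim_{\varepsilon\to0}\frac{2(\mathsf E(\tau)-\mathsf E(0))}{\varepsilon^2}=\|\mathbb P(\theta_*W^\perp)\|_2^2+\int\theta_*\,W\cdot\nabla(W\cdot\nabla\psi).
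\]

Choose $W=(\sin2\pi kx_2,0)$ and let $k\to\infty$. The field $W^\perp$ is bounded and is the gradient of a function of size $1/k$. So the first term tends to zero, as one sees by approximating $\theta_*$ in $L^2$ by smooth functions. It follows that $\int\theta_*\partial_1^2\psi\ge0$, and likewise $\int\theta_*\partial_2^2\psi\ge0$. These two integrals add up to $-\|\theta_*\|_2^2$. Hence $\theta_*=0$, which proves the claim.

\medskip\noindent\emph{Step 2. Removing the stirring.}\smallskip

Let $\delta>0$. For a solution of \eqref{eq:stir} with datum $\om_0$, put $\varpi=\theta+\curl w$. Then $v=K\star\varpi=u+w$ and
\[
\pt\varpi+\dive(v\varpi)=\pt\curl w+\dive(v\curl w).
\]
The hypotheses of Theorem \ref{teo:close} therefore hold on any time interval, once $\varepsilon_0$ is small in terms of $\delta$ and $\|\om_0\|_\infty$.

By Step 1 we can stir until $\|K\star\theta\|_2\le\delta$. We then continue with $w=0$, which conserves the energy, for as long as we wish. For every large $T$, Theorem \ref{teo:close} gives a smooth solution $\om$ of \eqref{eq:E} with
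\begin{equation}\label{eq:dense}
\|\om(0)-\om_0\|_1\le C\delta,\qquad \frac1T\int_0^T\|K\star\om\|_1\,dt\le C\delta .
\end{equation}

\medskip\noindent\emph{Step 3. Category.}\smallskip

Let $\mathcal O_k\subset L^1_0$ consist of the data which admit a time $T\ge k$ and a neighbourhood with the following property: all renormalized weak solutions on $[0,T]$ starting in the neighbourhood are within $1/k$ of each other in $C([0,T];L^1)$, and satisfy $T^{-1}\int_0^T\|u\|_1\,dt<1/k$.

The set $\mathcal O_k$ is open. For small $\delta$ it contains the datum $\om(0)$ in \eqref{eq:dense}, by Theorem \ref{teo:comp} and uniqueness for bounded data. So it is dense. A datum in $\bigcap_k\mathcal O_k$ has a global renormalized weak solution by Theorem \ref{teo:comp}. By the definition of $\mathcal O_k$, this solution is unique and has the stated lower limit.

Finally, choose $t_n\to\infty$ with $\|u(t_n)\|_1\to0$. The functions $\om(t_n)$ are equimeasurable, hence equi-integrable, and they tend to zero as distributions. Thus they tend to zero weakly in $L^1$. \qed

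\begin{thebibliography}{99}
\bibitem{LM} C. Lacave, E. Miot, \emph{Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex}, SIAM J. Math. Anal. 41 (2009).
\end{thebibliography}

\end{document}
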